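\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{mathtools,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textup{(\roman*)}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\tS}{\widetilde S}
\newcommand{\bE}{\overline E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
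\newcommand{\cQ}{\mathcal Q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\err}{\mathrm{Err}}

\title{Stability of matter and thermodynamic limit\\ for the Bogoliubov--Dirac--Fock model of crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The known theorems on the stability of relativistic matter, like the Dirac--Fock theory of crystals, leave out the polarization of the Dirac sea. In this paper we include it, through the Bogoliubov--Dirac--Fock model with exchange term, point nuclei of charge at most $Z$ and ultraviolet cut-off $\Lambda$. Each nucleus then has a self-energy that diverges with $\Lambda$. We prove that matter is stable once these self-energies are subtracted, with constants independent of $\Lambda$, when $\alpha Z$ and $\alpha\log\Lambda$ are small. We also define the corresponding periodic model, prove that it has ground states, and derive it as the thermodynamic limit of finite crystals. This second result holds for all $\alpha<4/\pi$ and requires no smallness of $\alpha Z$.
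\end{abstract}

\section{Introduction}

In a solid made of heavy elements the inner electrons are relativistic, and their kinetic energy has to be described by the Dirac operator. As for any model of bulk matter, two questions come first. Is the energy bounded from below by a multiple of the number of particles? Does the energy per cell of a large piece of crystal converge to that of a periodic problem? Without relativity, the first question, stability of matter, was settled by Dyson and Lenard and by Lieb and Thirring (see \cite{LS}). For the second, the thermodynamic limit, we refer to \cite{LiSi} for the Thomas--Fermi model, to \cite{CLL,CDL} for the reduced Hartree--Fock model, and to \cite{Fef,HLSo2} for the existence of the limit in the Schr\"odinger theory.

Catto, Meng, Paturel and S\'er\'e \cite{CMPS} have defined a periodic Dirac--Fock model, and have obtained ground states for neutral crystals with up to $17$ electrons per cell. Since the Dirac--Fock energy is unbounded from below, they had to postulate the periodic model rather than derive it. They point to the Bogoliubov--Dirac--Fock (BDF) model as the better founded theory, and leave open its application to crystals. This is our subject.

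The BDF model of Chaix and Iracane \cite{CI} is the Hartree--Fock approximation of quantum electrodynamics without photons. Its variable describes the electrons and the Dirac sea together. The stability of the free vacuum was proved in \cite{CIL,BBHS}. Hainzl, Lewin and S\'er\'e constructed the polarized vacuum \cite{HLS1,HLS2} and ground states of molecules \cite{HLS3}, and Hainzl, Lewin and Solovej studied the infinite-volume limit for a fixed nuclear density \cite{HLSo}. All these works on the polarized vacuum use a cut-off $\Lambda$, which cannot be removed \cite{HLS2}.

The lower bound on the energy in \cite{HLS1,HLS2} is minus the Coulomb energy of the nuclear density, and this is infinite for point nuclei. The divergence is real: one point nucleus of charge $Z$ lowers the energy of the sea by at least a constant times $(\alpha Z)^2\Lambda$. That amount is a correction to the nuclear mass and has to be subtracted. Stability of matter means that what remains is bounded from below independently of $\Lambda$, for arbitrarily many nuclei in arbitrary positions. The question does not arise for the pseudo-relativistic model \cite{Con,FdL,LY} or for the no-pair models \cite{LSS,LL}, where the sea cannot be polarized. To our knowledge it has not been answered in any model with a polarized sea. The closest work that we know is Sok's analysis of two electrons without nuclei \cite{Sok}.

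We answer it when $\alpha Z$ and $\alpha\log\Lambda$ are small, that is, for cut-offs up to $e^{c/\alpha}$. The subtracted energy is then at least $1-O(\alpha Z+\alpha\log\Lambda)$ times the rest energy of the electrons, plus a repulsion between neighboring nuclei (Theorem~\ref{th:stab}). We also construct ground states of BDF crystals and prove the thermodynamic limit, exchange term included (Theorem~\ref{th:cryst}). The latter theorem applies to all chemical elements at the physical value of $\alpha$.

The main difficulty is that the self-energies must cancel exactly. We cannot spend a fixed fraction of the kinetic energy, as proofs of stability usually do, because that fraction is of order $\Lambda$ per nucleus. Our method is to localize the Lagrange multiplier of the Pauli constraint. From earlier work we take the electrostatic screening of Baxter \cite{Bax} and Lieb--Yau \cite{LY}, the control of the exchange term by Kato's inequality \cite{BBHS}, and the idea of building the vacuum by a fixed point \cite{HLS1}, for which point nuclei require different norms.

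Some limitations should be mentioned. The smallness condition in Theorem~\ref{th:stab} is not explicit, and we do not claim that it covers $\alpha=1/137$. We use the free Dirac sea as reference, as in \cite{CI,HLS1,HLS2}, and not the dressed sea of \cite{HLSo}. Finally, the thermodynamic limit is an infimum over supercells, and we do not decide when one cell suffices.

\section{General setting of the model and main results}

\subsection{Preliminaries and functional framework}

The electron mass, the speed of light and $\hbar$ are set to $1$. Let $D^0=\boldsymbol\alpha\cdot p+\beta$, $p=-i\nabla$, be the free Dirac operator on $L^2(\R^3;\mathbb C^4)$. For a cut-off $\Lambda\ge3$ we put
\[
E=|D^0|=\sqrt{1+p^2},\qquad S=D^0/E,\qquad P^\pm=\tfrac12(1\pm S),\qquad \Pi=\one(|p|\le\Lambda),\qquad L=\log\Lambda .
\]
The even and odd parts of an operator are $T^e=\frac12(T+STS)$ and $T^o=\frac12(T-STS)$. We write $\{T,T'\}=TT'+T'T$ and $\langle T,T'\rangle=\Tr(T^*T')$. The norm $\|\cdot\|_2$ is the Hilbert--Schmidt or the $L^2$ norm, and $\tr$ is the trace on $\mathbb C^4$.

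\begin{definition}[BDF states]
A self-adjoint operator $Q$ is \emph{admissible} if $Q=\Pi Q\Pi$ and $-P^-\le Q\le P^+$. Its kernel is then smooth and bounded, and its density is $\rho_Q(x)=\tr Q(x,x)$. We denote by $\cQ$ the set of admissible $Q$ for which $Q^e$ is trace class. The net number of electrons of $Q\in\cQ$ is $N(Q)=\Tr Q^e$.
\end{definition}

The density matrix of the electrons and the sea is $P=P^-+Q$, and the Pauli principle reads
\begin{equation}\label{eq:pauli}
\Gamma_Q:=SQ^e-Q^2=P-P^2\ge0 .
\end{equation}
Thus every $Q\in\cQ$ is Hilbert--Schmidt. The direct and exchange energies are given by
\[
D(\rho)=4\pi\int\frac{|\widehat\rho(k)|^2}{|k|^2}\,dk,\qquad X(T)=\langle T,R_T\rangle,\qquad R_T(x,y)=\frac{T(x,y)}{|x-y|}.
\]
One has $D(\rho_Q)<\infty$ on $\cQ$ \cite[Lemma 1]{HLS3}. Kato's inequality $|x|^{-1}\le\frac\pi2|p|$ gives
\begin{equation}\label{eq:kato}
X(T)\le\tfrac\pi2\|E^{1/2}T\|_2^2 .
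\end{equation}

\subsection{The BDF model for molecules and for crystals}

Consider $K$ nuclei of charges $Z_k>0$ at distinct points $x_k$, and let
\[
v_k(x)=\frac{\alpha Z_k}{|x-x_k|},\qquad v=\sum_kv_k,\qquad U=\sum_{k<l}\frac{Z_kZ_l}{|x_k-x_l|},\qquad d_k=\min_{l\ne k}|x_k-x_l| .
\]
The BDF energy of $Q\in\cQ$ is
\begin{equation}\label{eq:bdf}
\cE(Q)=\Tr(D^0Q^e)-\int v\rho_Q+\frac\alpha2D(\rho_Q)-\frac\alpha2X(Q)+\alpha U .
\end{equation}
Integrals against $\rho_Q$ are understood in Fourier space, where $\widehat{\rho_Q}$ is supported in $|k|\le2\Lambda$.

For a crystal we put a nucleus of charge $Z$ at each point of $\ell\mathbb Z^3$. Let $C_n=[-\frac\ell2,(n-\frac12)\ell)^3$, and let $\cQ_n$ be the set of admissible operators that commute with the translations of $n\ell\mathbb Z^3$. Let $G_\ell$ be the $\ell\mathbb Z^3$-periodic Coulomb potential with zero mean, and $M_\ell=\lim_{x\to0}(G_\ell(x)-|x|^{-1})$. For admissible $Q$, the density of kinetic and exchange energy is
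\[
\kappa_Q(x)=\tr\big(E^{1/2}SQ^eE^{1/2}\big)(x,x)-\frac\alpha2\int_{\R^3}\frac{|Q(x,y)|^2}{|x-y|}\,dy .
\]
We define the periodic BDF energy per cell of $Q\in\cQ_n$ by
\[
\cE_n^{\rm per}(Q)=\frac1{n^3}\int_{C_n}\Big(\kappa_Q-\alpha ZG_\ell\rho_Q+\frac\alpha2(\rho_Q*G_{n\ell})\rho_Q\Big)+\frac\alpha2Z^2M_\ell ,
\]
the convolution being taken over $C_n$.

\subsection{Ground state energies and main results}

The self-energy $e(Z)$ is the infimum of \eqref{eq:bdf} over $\cQ$ for a single nucleus of charge $Z$. It depends on $\alpha$ and $\Lambda$.

\begin{theorem}[Stability of matter]\label{th:stab}
For every $\theta\in(0,1]$ there are $\varepsilon_0,c,C>0$, depending only on $\theta$, with the following property. Suppose that
\[
\varepsilon:=\alpha Z+\alpha\log\Lambda\le\varepsilon_0 .
\]
Then for all $K\ge2$, all positions $x_k$, all charges $Z_k\in[\theta Z,Z]$ and all $Q\in\cQ$,
\begin{equation}\label{eq:main}
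\cE(Q)-\sum_{k=1}^Ke(Z_k)\ \ge\ (1-C\varepsilon)\,|N(Q)|+c\,\alpha Z^2\sum_{k=1}^K\frac1{d_k}.
\end{equation}
\end{theorem}

\begin{remark}
The rest energy of $N$ electrons is $N$, so \eqref{eq:main} bounds the binding energy per electron by $C\varepsilon$. The number of electron--positron pairs is not restricted. The subtraction is necessary, because $e(Z)\le-c(\alpha Z)^2\Lambda$ by Proposition~\ref{prop:one}. For identical nuclei $\theta=1$, and for integer charges one may take $\theta=1/Z$.
\end{remark}

For the $n^3$ nuclei of the crystal that lie in $C_n$, let $E_n=\inf_{\cQ}\cE$, and let $E_n^0$ be the infimum under the neutrality condition $N(Q)=Zn^3$. The periodic ground state energy is
\[
I_n=\inf\Big\{\cE_n^{\rm per}(Q):\ Q\in\cQ_n,\ \int_{C_n}\rho_Q=Zn^3\Big\}.
\]

\begin{assumption}\label{ass}
We have $0<\alpha<4/\pi$ and $Z/\ell^3<\rho_{\max}:=\Lambda^3/(3\pi^2)$.
\end{assumption}

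\begin{theorem}[Ground states of crystals and thermodynamic limit]\label{th:cryst}
Let Assumption~\ref{ass} hold.
\begin{enumerate}
\item Each $I_n$ is attained. For every minimizer $Q$, the operator $P^-+Q$ is a projector, and there is $\lambda\in\R$ such that, on the range of $\Pi$,
\begin{equation}\label{eq:scf}
\one_{(-\infty,\lambda)}(H_Q)\le P^-+Q\le\one_{(-\infty,\lambda]}(H_Q),
\end{equation}
where $H_Q=\Pi(D^0-\alpha ZG_\ell+\alpha\rho_Q*G_{n\ell}-\alpha R_Q)\Pi$.
\item We have
\[
\lim_{n\to\infty}\frac{E_n}{n^3}=\lim_{n\to\infty}\frac{E_n^0}{n^3}=\lim_{n\to\infty}I_n=\inf_{n\ge1}I_n .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The number $\rho_{\max}$ is the density of $\Pi P^+$. The second condition in Assumption~\ref{ass} thus only says that the cut-off leaves room for the electrons. For $Z=79$, $\alpha=1/137$ and $\ell\approx10^3$, the assumption holds for every $\Lambda\ge3$.
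\end{remark}

Applying Theorem~\ref{th:stab} to $E_n^0$ gives the following.

\begin{corollary}
Under Assumption~\ref{ass}, if $\varepsilon\le\varepsilon_0$, then $I_n-e(Z)\ge(1-C\varepsilon)Z+c\alpha Z^2/\ell$ for all $n$. The constants $\varepsilon_0,c,C$ are universal.
\end{corollary}

\section{Sketch of proof of Theorem \ref{th:stab}}

We shall prove a stronger statement, which measures the distance from $Q$ to a reference operator.

\begin{theorem}[Coercivity]\label{th:coer}
Under the hypotheses of Theorem~\ref{th:stab}, there is a self-adjoint Hilbert--Schmidt operator $Q_*$ with $\|Q_*\|\le C\varepsilon$ such that, for all $Q\in\cQ$,
\[
\cE(Q)-\sum_ke(Z_k)\ge(1-C\varepsilon)\Tr(E\gamma_Q)+c\,\alpha Z^2\sum_k\frac1{d_k},\qquad \gamma_Q:=(Q-Q_*)^2+\Gamma_Q .
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:stab} from Theorem \ref{th:coer}]
It suffices to show that $\Tr\gamma_Q\ge(1-\|Q_*\|)^2|N(Q)|$. If $P$ is a projector, then $N(Q)=\dim\ker(Q-1)-\dim\ker(Q+1)$ (see \cite{ASS} and \cite[Lemma 2]{HLS1}), and the claim follows by taking the trace over these two kernels.

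In general $\Gamma_Q$ is trace class, so the spectrum of $P$ in $(0,1)$ consists of eigenvalues with $\sum\lambda_j(1-\lambda_j)<\infty$. Replace them by independent Bernoulli variables with means $\lambda_j$. This gives a random projector whose difference from $P$ has mean zero and finite expected trace norm. Both $N(Q)$ and $\Tr\gamma_Q=\Tr(SQ^e)-2\langle Q_*,Q\rangle+\|Q_*\|_2^2$ are affine in $Q$, so we may take expectations.
\end{proof}

\noindent{\bf Strategy for the proof of Theorem \ref{th:coer}.}
We first replace the direct term by a linear one, by means of a trial potential $\varphi$. Taking $\varphi$ close to $\max_kv_k$ gains an energy of order $\alpha Z^2/d_k$ for each nucleus.

The Pauli constraint \eqref{eq:pauli} is quadratic. After adding an operator-valued Lagrange multiplier, the energy becomes a quadratic polynomial in $Q$. For one nucleus we determine the multiplier and the critical point exactly. For many nuclei we cut both off at a distance of order $d_k$ and add up the pieces. The resulting $Q_*$ is not admissible, but it is an approximate critical point of the polynomial, which is all we need. The errors are of order $(\alpha Z)^2\log\Lambda/d_k$, hence smaller than the gain by the factor $\alpha\log\Lambda$. Kinetic energy is only spent on $Q-Q_*$.

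\medskip
\noindent{\bf Organization of the paper.}
Section~\ref{sec:est} gathers the basic estimates, two of which are proved in Appendices~\ref{app:A} and~\ref{app:B}. Section~\ref{sec:one} treats one nucleus. Theorem~\ref{th:coer} is proved in Section~\ref{sec:glue} and Theorem~\ref{th:cryst} in Section~\ref{sec:cryst}.

\section{Fundamental estimates}\label{sec:est}

From now on
\[
a=\alpha Z,\qquad A=a^2L .
\]
Except in Section~\ref{sec:cryst}, $\varepsilon=a+\alpha L$ is small, and $\lesssim$ hides constants that depend at most on $\theta$.

\subsection{Weighted norms and kernels}

Let $\bE(p,p')=E(p)+E(p')$ and $\|T\|_\pm^2=\iint\bE^{\pm1}|\widehat T(p,p')|^2\,dp\,dp'$. These two norms are dual to each other, and
\begin{equation}\label{eq:norms}
\begin{gathered}
\|T\|_+^2=\|E^{1/2}T\|_2^2+\|TE^{1/2}\|_2^2,\qquad \|R_T\|_-\lesssim\|T\|_+,\\
\|T\|_-\le\min\{\|E^{-1/2}T\|_2,\|TE^{-1/2}\|_2\},
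\end{gathered}
\end{equation}
where \eqref{eq:kato} was used. Left or right multiplication by an operator $B$ is bounded for both norms, with a constant $\lesssim\|B\|_{\rm reg}:=\max_{s=\pm1/2}\|E^sBE^{-s}\|$. We use these facts without further mention.

Fix a smooth radial function $0\le\vartheta\le1$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Put $\tS=S\,\vartheta(p/\Lambda)$, so that $\tS\Pi=S\Pi$. Since $|\partial^m\tS(p)|\le C_mE(p)^{-|m|}$ uniformly in $\Lambda$,
\begin{equation}\label{eq:S}
|\tS(p)-\tS(p')|\lesssim\sigma(p,p'):=\frac{|p-p'|}{\bE(p,p')},\qquad|\tS(x,y)|\lesssim|x-y|^{-3}.
\end{equation}
For $s=0,1,2$ we define the weights
\[
\omega_s(p,p')=\frac{g(\log E(p)-\log E(p'))}{E(p)^{3/2}E(p')^{3/2}\,\sigma(p,p')^s},\qquad g(t)=\frac{e^{-|t|}}{(1+|t|)^2}.
\]
They increase with $s$. We write $T\prec\omega$ when $|\widehat T(p,p')|\lesssim\omega(p,p')$.

\begin{lemma}[Calculus of kernels]\label{lem:ker}\leavevmode
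\begin{enumerate}
\item If $T,T'\prec\omega_1$ and $H\prec\bE\omega_2$, then $TT'\prec\omega_0$ and $HT,\,TH,\,R_T\prec\bE\omega_1$.
\item If $|\widehat f(k)|\le|k|^{-2}$, then the multiplication operator $f$ satisfies $f\prec\bE\omega_2$ and $[\tS,f]\prec\bE\omega_1$.
\item If $H\prec\bE\omega_2$, then $\|E^{-s}HE^{s-1}\|\lesssim1$ for $0\le s\le1$.
\item If $H\prec\bE\omega_1$, then $\int|\widehat H(p,p')|^2dp'\lesssim1/E(p)$. If moreover $\widehat H$ vanishes for $\min(|p|,|p'|)>2\Lambda$, then $\|E^{-s}HE^{s-1}\|_2^2\lesssim L$ for $0\le s\le1$.
\end{enumerate}
\end{lemma}

Taking $H=ET$ and $H=TE$, we obtain
\begin{equation}\label{eq:T}
T=\Pi T\Pi\prec a\omega_1\quad\Longrightarrow\quad\|E^sTE^{-s}\|\lesssim a,\quad\|E^sTE^{-s}\|_2^2\lesssim A\qquad(|s|\le1).
\end{equation}

\subsection{Localization estimates}

For $r>0$ let
\[
\chi_r=\vartheta(\cdot/r),\qquad\zeta_r=1-\chi_r,\qquad\mu_r=\min(E,1/r),\qquad\varpi_r=\big(1+r^2(|p|-\Lambda)^2\big)^{-1}.
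\]
The multiplier $\varpi_r$ singles out the momenta near the cut-off sphere. It satisfies $\int\varpi_rE^{-2}dp\lesssim1/r$, so Lemma~\ref{lem:ker}(iv) gives
\begin{equation}\label{eq:edge}
H\prec a\bE\omega_1\quad\Longrightarrow\quad\|(\varpi_r/E)^{1/2}H\|_2^2\lesssim a^2/r .
\end{equation}

\begin{lemma}[Cut-off functions]\label{lem:cut}
Let $\chi=\chi_r$. The following estimates hold for all $r>0$, and also after a translation.
\begin{enumerate}
\item $\|(r+|x|)^{-1/2}\mu_r^{-1/2}\|\lesssim1$ and $\|\chi\|_{\rm reg}\lesssim1$.
\item If the functions $\chi_k=\chi_{r_k}(\cdot-x_k)$ have disjoint supports, then
\begin{gather*}
\sum_k\|E^{1/2}\chi_kf\|_2^2\lesssim\|E^{1/2}f\|_2^2+\sum_k\frac1{r_k}\int_{\operatorname{supp}\chi_k}|f|^2,\\
\Big\|\sum_kT_k\chi_k\Big\|_+^2\lesssim\sum_k\|T_k\|_+^2,\qquad\Big\|\sum_k\chi_kT\chi_k\Big\|_+\lesssim\|T\|_+ .
\end{gather*}
\item $\|\mu_r^{-1/2}[E,\chi]\|+\|\mu_r^{-1/2}[\tS,\chi]E\|\lesssim r^{-1/2}$, and $\|E^s[\tS,\chi]\|\lesssim r^{-s}$ for $0\le s\le1$.
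\item $\|(E\varpi_r)^{-1/2}[\Pi,\chi](E/\varpi_r)^{1/2}\|\lesssim1$, and $\|(E\varpi_r)^{1/2}\chi f\|_2\lesssim\|(E\varpi_r+1/r)^{1/2}f\|_2$.
\item $\|E^{-1/2}[\tS,f]\|_2^2\lesssim L\|\nabla f\|_2^2$ for $f\in\dot H^1(\R^3)$.
\item If $|\widehat f(k)|\le|k|^{-2}$, then $\int_{B(0,r)}|f|^2\lesssim r$ and $\|E^{-1/2}[\tS,\chi]f\|_2^2\lesssim L/r$.
\end{enumerate}
\end{lemma}

Since $\mu_r\le E$ and $\varpi_r\le1$, the left factors $\mu_r^{-1/2}$ and $(E\varpi_r)^{-1/2}$ in (iii) and (iv) may be replaced by $E^{-1/2}$.

\subsection{The energy as a quadratic polynomial}

Let $\varphi$ be a real function which is the sum of finitely many Coulomb potentials and of an element of $\dot H^1$. Set
\[
\cF_\varphi(Q)=\Tr(D^0Q^e)-\int\varphi\rho_Q-\frac\alpha2X(Q).
\]
Let $w$ and $T$ be self-adjoint Hilbert--Schmidt operators with $\|T\|_+<\infty$. To the triple $(\varphi,w,T)$ we attach
\begin{equation}\label{eq:triple}
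\begin{gathered}
y=w-\tfrac12\{\tS,\varphi\},\qquad Y=E+y,\qquad\cB=\tfrac12\{\tS,w\}+\tfrac14[\tS,[\tS,\varphi]],\\
\cA(T)=\langle T,YT\rangle-\tfrac\alpha2X(T),\qquad F=\{Y,T\}-\alpha R_T-\cB .
\end{gathered}
\end{equation}
The operator $Y$ is the multiplier of the constraint \eqref{eq:pauli}.

\begin{lemma}\label{lem:id}
For every $Q\in\cQ$, with $\gamma=(Q-T)^2+\Gamma_Q$,
\[
\cF_\varphi(Q)=-\cA(T)+\langle F,Q\rangle+\Tr(Y\gamma)-\frac\alpha2X(Q-T).
\]
\end{lemma}

\begin{proof}
We have $\Tr(YSQ^e)=\Tr(D^0Q^e)+\frac12\langle\{\tS,w\},Q\rangle-\int\varphi\rho_{Q^e}$ and $\frac14[S,[S,\varphi]]=\varphi^o$. Since $SQ^e=Q^2+\Gamma_Q$, it follows that $\cF_\varphi(Q)=\Tr(Y\Gamma_Q)+\cA(Q)-\langle\cB,Q\rangle$. Now expand the quadratic form $\cA$ around $T$.
\end{proof}

\section{The vacuum polarized by one nucleus}\label{sec:one}

In this section there is one nucleus, at the origin, and $v=a/|x|$.

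\begin{proposition}[The vacuum and its multiplier]\label{prop:one}
There are $q\in\cQ$ with $\Gamma_q=0$ and a self-adjoint operator $w=\Pi w\Pi$ such that, with $\psi=\alpha\rho_q*|x|^{-1}$ and $u=v-\psi$,
\begin{equation}\label{eq:size}
q\prec a\omega_1,\qquad w\prec a\bE\omega_1,\qquad|\widehat\psi(k)|\lesssim\alpha La\,|k|^{-2}.
\end{equation}
The objects \eqref{eq:triple} attached to $(u,w,q)$ satisfy $y\prec a\bE\omega_2$, $F\prec a\bE\omega_1$, $\Pi F\Pi=0$ and
\begin{equation}\label{eq:eZ}
e(Z)\le\cE(q)=-\cA(q)-\frac{\|\nabla\psi\|_2^2}{8\pi\alpha}\le-c\,a^2\Lambda .
\end{equation}
\end{proposition}

\begin{proof}
We look for $q=b+Sh$, where $b,h,w$ are self-adjoint operators on the range of $\Pi$, with $b$ odd and $h,w$ even. We regard $\psi$, $u$ and $y$ as functions of $(b,h,w)$ and solve
\begin{equation}\label{eq:sys}
\begin{aligned}
\{E,b\}&=\Pi\big(u^o+\alpha R_q^o-\{y,b\}\big)\Pi,\\
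h&=b^2+h^2,\\
w&=\Pi\big(\{E,b^2+h^2\}+\{y,h\}-\alpha SR_q^e\big)\Pi .
\end{aligned}
\end{equation}
The right sides have the correct parities because $\Pi y\Pi$ is even. We use the complete norm
\[
\mathcal N=\|\widehat b/\omega_1\|_\infty+\|\widehat h/\omega_0\|_\infty+\|\widehat w/(\bE\omega_1)\|_\infty .
\]
As $b$ is odd, $2\tr\widehat b(p,p')=\tr[S(p')(S(p')-S(p))\widehat b(p,p')]$. Hence $|\tr\widehat q\,|\lesssim\mathcal N\omega_0$ by \eqref{eq:S}, and
\[
|\widehat{\rho_q}(k)|\lesssim\mathcal N\int_{|p|\le\Lambda}E(p)^{-3}dp\lesssim\mathcal NL,\qquad|\widehat\psi(k)|\lesssim\alpha L\mathcal N|k|^{-2}.
\]
Divide the first equation of \eqref{eq:sys} by $\bE$. By Lemma~\ref{lem:ker}(i)--(ii), the right side of the system is the sum of a constant of norm $O(a)$, a linear map of norm $O(\varepsilon)$ and a bounded quadratic map. It is therefore a contraction of a ball of radius $O(a)$. Its fixed point satisfies \eqref{eq:size}, and the bounds on $y$ and $F$ follow from the same lemma.

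By \eqref{eq:T}, $b$ and $h$ have small norms. The second equation then gives $1-2h=(1-4b^2)^{1/2}$. Thus $h$ commutes with $b$, and $q^2=b^2+h^2=h=Sq^e$. So $P^-+q$ is a projector and $q\in\cQ$. The first and third equations are the odd and even parts of $\Pi F\Pi=0$.

Lemma~\ref{lem:id} with $Q=T=q$ gives $\cF_u(q)=-\cA(q)$, which is the equality in \eqref{eq:eZ}. Finally, $\cA(q)\gtrsim\|q\|_+^2$ by Lemma~\ref{lem:ker}(iii) and \eqref{eq:kato}. The first equation and the bound $|\widehat u|\ge\widehat v/2$ yield
\[
\|q\|_+^2\gtrsim\|\Pi u^o\Pi\|_-^2\gtrsim a^2\Lambda^{-5}\iint_{|p|,|p'|\le\Lambda}|S(p)-S(p')|^2\,dp\,dp'\gtrsim a^2\Lambda .\qedhere
\]
\end{proof}

The next lemma shows that the part of this energy lying outside a ball of radius $r$ is only $O(A/r)$.

\begin{lemma}[Decay estimates]\label{lem:tail}
For every $r>0$, with $\zeta=\zeta_r$ and $\delta=(A/r)^{1/2}$,
\[
\|\zeta q\|_++\|\zeta[S,q]\|_++\|\zeta w\|_-+\|\zeta Yq\|_-+L^{1/2}\|\nabla(\zeta\psi)\|_2\lesssim\delta .
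\]
\end{lemma}

\begin{proof}
Let $\chi=\chi_r$, and introduce the finite quantities
\[
\tau=\|\zeta b\|_++\|\zeta h\|_++\|\zeta w\|_-,\qquad\tau'=L^{1/2}\|\nabla(\zeta\psi)\|_2 .
\]

\emph{Step 1: commutators.} Let $T=\Pi T\Pi\prec a\omega_1$ and $H\prec a\bE\omega_1$. Lemma~\ref{lem:cut}(iii)--(iv), Lemma~\ref{lem:ker}(iv), \eqref{eq:T} and \eqref{eq:edge} give
\begin{equation}\label{eq:comm}
\|[\tS,\chi]T\|_++\|[E,\chi]T\|_-+\|[\tS,\chi]H\Pi\|_-+\|[\Pi,\chi]H\|_-\lesssim\delta .
\end{equation}
In particular, $\zeta q$, $\zeta Sq$ and $\zeta[S,q]=2\zeta Sb$ have $\|\cdot\|_+$ norms $O(\tau+\delta)$. Next,
\[
\zeta yT=\zeta wT-\tfrac12\{\tS,u\}\zeta T-\tfrac12[\tS,\chi]uT-\tfrac12u[\tS,\chi]T .
\]
The operators $E^{-1/2}uE^{-1/2}$ and $E^{-1/2}yE^{-1/2}$ have norms $O(a)$, and $\|T\|_{\rm reg}\lesssim a$. Hence
\begin{equation}\label{eq:yT}
\|\zeta yT\|_-+\|\zeta Ty\|_-\lesssim\delta+a\|\zeta T\|_++a\|\zeta w\|_- .
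\end{equation}

\emph{Step 2: $\tau\lesssim\delta+\tau'$.} From $h=q^2$ we get $\|\zeta h\|_+\lesssim a(\tau+\delta)$. We have $\Pi u^o\Pi=\frac12\Pi\tS[\tS,u]\Pi$ and $\zeta[\tS,u]=[\tS,\zeta u]+[\tS,\chi]u$. Since $\|\nabla(\zeta v)\|_2^2\lesssim a^2/r$, Lemma~\ref{lem:cut}(v)--(vi) gives $\|\zeta[\tS,u]\|_-\lesssim\delta+\tau'$.

Multiply the first and third equations of \eqref{eq:sys} by $\zeta$ on the left. Move $\zeta$ through $E$, $\Pi$ and $\tS$ by means of \eqref{eq:comm}. Using \eqref{eq:yT}, $\zeta R_q=R_{\zeta q}$ and $\|\{E,T\}\|_-=\|T\|_+$, we find
\[
\|\zeta b\|_+\lesssim\delta+\tau'+\varepsilon\tau,\qquad\|\zeta w\|_-\lesssim\delta+\|\zeta h\|_++\varepsilon\tau .
\]
For small $\varepsilon$ the claim follows.

\emph{Step 3: $\tau'\lesssim\delta$.} Let $f=\zeta\psi$. Testing $-\Delta\psi=4\pi\alpha\rho_q$ with $\zeta f$ and using Lemma~\ref{lem:cut}(vi), we get
\[
\|\nabla f\|_2^2=4\pi\alpha\int\zeta f\rho_q+\int\psi^2|\nabla\zeta|^2=4\pi\alpha\int\zeta f\rho_q+O(a^2/r).
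\]
Since $q=Sq^2+\frac12[\tS,Sb]$,
\[
\int\zeta f\rho_q=\Tr(\zeta Sq\cdot qf)+\tfrac12\Tr([f,\tS]\cdot\zeta Sb)+\tfrac12\Tr(\psi[\zeta,\tS]\cdot Sb\zeta).
\]
By the Sobolev inequalities, $\|qf\|_-\le\|q\|_2\|fE^{-1/2}\|\lesssim A^{1/2}\|f\|_{L^6}\lesssim\tau'$. By Lemma~\ref{lem:cut}(v)--(vi), $\|[f,\tS]\|_-\lesssim\tau'$ and $\|\psi[\zeta,\tS]\|_-\lesssim\delta$. The other factor in each trace has $\|\cdot\|_+$ norm $O(\tau+\delta)$. With Step 2 we obtain $\tau'^2\lesssim\delta^2+\alpha L(\tau'+\delta)^2$, hence $\tau+\tau'\lesssim\delta$. The bound on $\zeta Yq$ now follows from \eqref{eq:comm} and \eqref{eq:yT}.
\end{proof}

\section{Proof of Theorem \ref{th:coer}}\label{sec:glue}

\subsection{The trial potential and the reference operator}

Let $q_k,w_k,\psi_k,u_k,Y_k,\cB_k,\cA_k,F_k$ be the objects of Section~\ref{sec:one} for the charge $Z_k$, translated to $x_k$. Set
\[
r_k=\frac{\theta d_k}{100},\qquad\fs=\sum_k\frac1{r_k},\qquad\delta_k=\Big(\frac A{r_k}\Big)^{1/2},\qquad V=\max_kv_k .
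\]
The balls $B_k=B(x_k,16r_k)$ are disjoint, and $V=v_k$ on $B_k$. We write $\chi_k^-$, $\chi_k$, $\chi_k^+$ for $\chi_r(\cdot-x_k)$ with $r=r_k/4$, $r_k$, $4r_k$ respectively. For a family of operators $(T_k)$ let $\cG(T)=\sum_k\chi_kT_k\chi_k$. We define
\[
\varphi=V-\sum_k\chi_k^+\psi_k,\qquad w_*=\cG(w),\qquad Q_*=\cG(q),
\]
and denote by $y_*,Y_*,\cB_*,\cA_*,F_*$ the objects \eqref{eq:triple} attached to this triple. Note that $\varphi=u_k$ on $B(x_k,4r_k)$ and that $\|Q_*\|\lesssim a$.

\begin{lemma}[Electrostatic gain]\label{lem:el}
For all $Q\in\cQ$,
\[
\cE(Q)\ge\cF_\varphi(Q)-\sum_k\frac{\|\nabla\psi_k\|_2^2}{8\pi\alpha}+c\,\frac{a^2}\alpha\fs-CA\fs .
\]
\end{lemma}

\begin{proof}
Let $\Psi_0=v-V$ and $\Psi=v-\varphi=\Psi_0+\sum_k\chi_k^+\psi_k$. Both lie in $\dot H^1$. Since $\frac\alpha2D(\rho)\ge\int\Psi\rho-\|\nabla\Psi\|_2^2/(8\pi\alpha)$, we have
\[
\cE(Q)\ge\cF_\varphi(Q)+\alpha U-\|\nabla\Psi\|_2^2/(8\pi\alpha).
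\]
Almost everywhere on $\{V=v_k\}$,
\[
\sum_{j\ne l}\nabla v_j\cdot\nabla v_l=2\nabla v\cdot\nabla\Psi_0-|\nabla\Psi_0|^2-\sum_{j\ne k}|\nabla v_j|^2 .
\]
The integrals over $\R^3$ of the left side and of $\nabla v\cdot\nabla\Psi_0$ both equal $8\pi\alpha^2U$. Therefore
\[
8\pi\alpha^2U-\|\nabla\Psi_0\|_2^2=\sum_j\int_{\{v_j<V\}}|\nabla v_j|^2\gtrsim a^2\fs,
\]
because $\{v_j<V\}$ contains the ball of radius $\theta d_j/4$ around a nearest neighbor of $x_j$.

The function $\Psi_0$ is harmonic in each $B_k$, so $\|\nabla\Psi\|_2^2=\|\nabla\Psi_0\|_2^2+\sum_k\|\nabla(\chi_k^+\psi_k)\|_2^2$. By \eqref{eq:size} and Lemma~\ref{lem:cut}(vi),
\[
\|\nabla(\chi_k^+\psi_k)\|_2^2=\int(\chi_k^+)^2|\nabla\psi_k|^2-\int\psi_k^2\chi_k^+\Delta\chi_k^+\le\|\nabla\psi_k\|_2^2+C\alpha A/r_k .\qedhere
\]
\end{proof}

\subsection{Positivity of the multiplier}

Fix $Q\in\cQ$ and write $Q'=Q-Q_*$, $\gamma=\gamma_Q$. For a number $\eta\in[\varepsilon,1]$ to be chosen at the end, all errors will be bounded by a multiple of
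\[
\err=\eta\Tr(E\gamma)+\eta^{-1}A\fs .
\]
Since $\|Q'\|_+^2\le2\Tr(E\gamma)$ and $\sum_k\delta_k^2=A\fs$, the Cauchy--Schwarz inequality shows that
\begin{equation}\label{eq:CS}
\sum_kt_k^2\lesssim A\fs+\|Q'\|_+^2\quad\Longrightarrow\quad\sum_k\delta_kt_k\lesssim\err .
\end{equation}
Define $W(x)=(r_l+|x-x_l|)^{-1}$ on the Voronoi cell of $x_l$. Then $\int W^4\lesssim\fs$ and $W\approx1/r_k$ on $B_k$. Outside the balls $B(x_k,r_k/4)$ we have $V\lesssim aW$ and $|\nabla V|\lesssim aW^2$.

\begin{lemma}\label{lem:pos}
We have $\Tr(|\varphi|\gamma)+|\Tr(y_*\gamma)|+\alpha X(Q')\lesssim\err$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:ker}(iii) gives $\pm w_k\lesssim aE$ and $v_k^2+\psi_k^2\lesssim a^2E^2$. Taking square roots, $v_k+|\psi_k|\lesssim aE$. By Lemma~\ref{lem:cut}(ii), applied with the radii $r_k$ and $8r_k$,
\[
\pm w_*\lesssim a(E+W),\qquad|\varphi|\lesssim a(E+W).
\]
Daubechies' inequality \cite{Dau} states that $\int\rho_\gamma^{4/3}\lesssim\Tr(|p|\gamma)$ when $0\le\gamma\lesssim1$. Hence
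\[
a\Tr(W\gamma)\lesssim a\,\fs^{1/4}(\Tr E\gamma)^{3/4}\le\eta\Tr(E\gamma)+a^4\eta^{-3}\fs\le\err .
\]
The same bound holds for $\tS\gamma\tS$. We conclude with $|\Tr(\{\tS,\varphi\}\gamma)|\le\Tr(|\varphi|\gamma)+\Tr(|\varphi|\tS\gamma\tS)$ and \eqref{eq:kato}.
\end{proof}

\subsection{The localization errors}

When $k$ is fixed we drop it from the notation and put $x_k=0$. We also write $\zeta'=\zeta_{r/2}$, so that $1-\chi^2=\zeta'(1-\chi^2)=(1+\chi)\zeta$. Lemma~\ref{lem:tail} applies to both $\zeta$ and $\zeta'$.

Let $m_k=\mu_{r_k}+E\varpi_{r_k}\le2E$. By \eqref{eq:T}, \eqref{eq:edge} and Lemma~\ref{lem:cut}(iv), $\|m^{1/2}\chi q\|_2\lesssim\delta$. As $Q_*\chi_k=\chi_kq_k\chi_k^2$, it follows from \eqref{eq:CS} that
\begin{equation}\label{eq:m}
\sum_k\delta_k\|m_k^{1/2}T\chi_k\|_2\lesssim\err\qquad\text{for }T\in\{Q_*,Q',Q\}.
\end{equation}
We call a family $(O_k)$ \emph{negligible} if $\|m_k^{-1/2}O_k\|_2\lesssim\delta_k$. Then $\sum_k|\langle O_k\chi_k,T\rangle|\lesssim\err$ for these three choices of $T$. By Lemma~\ref{lem:cut}(iii),
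\begin{equation}\label{eq:negl}
[E,\chi]q\ \text{ is negligible, and so is }\ [\tS,\chi]H\ \text{ whenever }\ \|E^{-1}H\|_2^2\lesssim A .
\end{equation}

\begin{lemma}\label{lem:J}
Let $J_k=(Y_*\chi_k-\chi_kY_k)q_k\chi_k$. Then $\sum_k|\langle J_k,T\rangle|\lesssim\err$ for $T=Q_*$ and for $T=Q'$.
\end{lemma}

\begin{proof}
Since $\varphi=u$ on $B(0,4r)$,
\[
Y_*\chi-\chi Y=\Big([E,\chi]-\tfrac12[\tS,\chi]u-\tfrac12\one_{|x|\le4r}\,u[\tS,\chi]\Big)-\chi w(1-\chi^2)-\tfrac12\one_{|x|>4r}\,\varphi\tS\chi .
\]
The bracket multiplied by $q$ is negligible. For its first two terms this is \eqref{eq:negl}. For the third we use $\|\mu_r^{-1/2}\one_{|x|\le4r}\|\lesssim r^{1/2}$ and $\|u[\tS,\chi]\|\lesssim a/r$.

We turn to $\chi w(1-\chi^2)$. By Lemma~\ref{lem:tail}, $\|(1-\chi^2)q\|_+\lesssim\delta$, whence
\begin{align*}
|\langle\chi w(1-\chi^2)q\chi,Q'\rangle|&\lesssim a\delta\,\|E^{1/2}Q'\chi\|_2,\\
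|\langle\chi w(1-\chi^2)q\chi,Q_*\rangle|&=|\langle(1-\chi^2)q,\zeta'w\,\chi^2q\chi^2\rangle|\lesssim\delta\,\|\zeta'w\|_-\|q\|_{\rm reg}\lesssim\delta^2 .
\end{align*}
These bounds are summed with \eqref{eq:CS}.

The last term does not contribute for $T=Q_*$, by the supports. For $T=Q'$ we use \eqref{eq:S}, $\|q_k\|\lesssim a$ and the Cauchy--Schwarz inequality. The sum over $k$ is then at most a constant times
\[
a\Big(\int|\varphi|\sum_k\frac{r_k^3\,\one_{|x-x_k|>4r_k}}{|x-x_k|^6}\,dx\Big)^{1/2}\big(\Tr|\varphi|\gamma\big)^{1/2}.
\]
Let $x$ lie in the Voronoi cell of $x_l$. For $k\ne l$ we have $|x-x_k|\ge\max(|x-x_l|,d_l/2)$. So every $k$ that contributes to the sum satisfies $|x-x_k|\gtrsim1/W(x)$. The $k$-th term is comparable to $\int_{B(x_k,r_k)}|x-x'|^{-6}dx'$, and these balls are disjoint. The sum is therefore $O(W^3)$. Finally, $\int_{B_k}|\varphi|\lesssim ar_k^2$ by Lemma~\ref{lem:cut}(vi), so $\int|\varphi|W^3\lesssim a\fs$. Lemma~\ref{lem:pos} ends the proof.
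\end{proof}

\begin{lemma}[Additivity of the self-energies]\label{lem:add}
We have $|\cA_*(Q_*)-\sum_k\cA_k(q_k)|\lesssim\err$.
\end{lemma}

\begin{proof}
Let $H_k=Y_kq_k-\frac\alpha2R_{q_k}$, so that $\cA_k(q_k)=\langle q_k,H_k\rangle$. The supports of the $\chi_k$ being disjoint,
\[
\cA_*(Q_*)=\sum_k\langle\chi_k^2q_k\chi_k^2,H_k\rangle+\sum_k\langle Q_*,J_k\rangle .
\]
The second sum is covered by Lemma~\ref{lem:J}. For each $k$,
\[
\langle q-\chi^2q\chi^2,H\rangle=\langle(1-\chi^2)q,\zeta'H\rangle+\langle\chi^2q(1-\chi^2),H\zeta'\rangle .
\]
Lemma~\ref{lem:tail} gives $\|\zeta'H\|_-\lesssim\delta$ and $\|H\zeta'\|_-\lesssim\|q\zeta'\|_+\lesssim\delta$. So this expression is $O(\delta^2)$.
\end{proof}

\begin{lemma}[$Q_*$ is almost critical]\label{lem:res}
We have $|\langle F_*,Q\rangle|\lesssim\err$.
\end{lemma}

\begin{proof}
Put $\xi_k=[\tS,u_k]$ and $\xi_*=[\tS,\varphi]$. Since $R_{Q_*}=\cG(R_q)$, a direct computation gives
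\[
F_*=\cG(F)+\sum_k(J_k+J_k^*)-\sum_k(O_k\chi_k+\chi_kO_k^*)-\tfrac14[\tS,\xi_*-\cG(\xi)],
\]
where $O=[\tS,\chi](\frac12w+\frac14\xi)$. The $J_k$ are treated in Lemma~\ref{lem:J}. The family $(O_k)$ is negligible by \eqref{eq:negl} and Lemma~\ref{lem:ker}(iv). Two terms remain.

\emph{The term $\cG(F)$.} Since $\Pi F\Pi=0$, we have $F=(1-\Pi)F+((1-\Pi)F\Pi)^*$. For $H=(1-\Pi)F$ and for $H=(1-\Pi)F\Pi$, the relation $Q=\Pi Q$ gives $\langle\chi H\chi,Q\rangle=\langle[\Pi,\chi]H\chi,Q\rangle$. The family $[\Pi,\chi]H$ is negligible by Lemma~\ref{lem:cut}(iv) and \eqref{eq:edge}.

\emph{The last term.} As $\chi_k\xi_k\chi_k=\chi_k\xi_*\chi_k$,
\[
\langle[\tS,\xi_*-\cG(\xi)],Q\rangle=\langle\xi_*,M\rangle,\qquad M=[\tS,Q]-\sum_k\chi_k[\tS,Q]\chi_k .
\]
We claim that
\begin{equation}\label{eq:M}
\|M\|_+^2\lesssim A\fs+\|Q'\|_+^2 .
\end{equation}
Indeed,
\[
[\tS,Q]=\cG([S,q])+\sum_k\big([\tS,\chi_k]q_k\chi_k-\chi_kq_k[\chi_k,\tS]\big)+[\tS,Q'] .
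\]
The contributions of the last two terms to $M$ obey \eqref{eq:M}, by \eqref{eq:comm} and Lemma~\ref{lem:cut}(ii). The first term contributes $\cG(\zeta[S,q]+\chi[S,q]\zeta)$, which obeys \eqref{eq:M} by Lemma~\ref{lem:tail}.

Now split $\varphi=\varphi^{\rm out}+\sum_k\chi_k^-u_k$, where
\[
\varphi^{\rm out}=\Big(1-\sum_k\chi_k^-\Big)V-\sum_k\chi_k^+(1-\chi_k^-)\psi_k .
\]
The gradient of the first term is $O(aW^2)$. For the others we use Lemma~\ref{lem:tail} and Lemma~\ref{lem:cut}(vi), and we obtain $\|\nabla\varphi^{\rm out}\|_2^2\lesssim a^2\fs$. By Lemma~\ref{lem:cut}(v) and \eqref{eq:M},
\[
|\langle[\tS,\varphi^{\rm out}],M\rangle|\lesssim(A\fs)^{1/2}\|M\|_+\lesssim\err .
\]
The operator $M$ is skew-adjoint, and its kernel vanishes on $B(x_k,r_k)\times B(x_k,r_k)$. By \eqref{eq:S}, the Cauchy--Schwarz inequality and Kato's inequality in $x$,
\begin{align*}
|\langle[\tS,\chi^-u],M\rangle|&\lesssim\iint_{|x|>r,\ |x'|<r/2}\frac{|u(x')|\,|M(x,x')|}{|x|^3}\,dx\,dx'\\
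&\lesssim r^{-1}\|u\|_{L^2(B(0,r))}\|E^{1/2}M\chi\|_2\lesssim\delta\,\|E^{1/2}M\chi\|_2 .
\end{align*}
The sum over $k$ is $O(\err)$ by \eqref{eq:M} and \eqref{eq:CS}.
\end{proof}

\subsection{End of the proof}

Apply Lemma~\ref{lem:id} to $(\varphi,w_*,Q_*)$. Lemmas~\ref{lem:pos}, \ref{lem:add} and~\ref{lem:res} give
\[
\cF_\varphi(Q)\ge-\sum_k\cA_k(q_k)+\Tr(E\gamma)-C\,\err .
\]
Together with Lemma~\ref{lem:el} and \eqref{eq:eZ}, this yields constants $c_0,C_0>0$, depending only on $\theta$, such that
\[
\cE(Q)\ge\sum_ke(Z_k)+(1-C_0\eta)\Tr(E\gamma)+\Big(c_0-C_0\frac{\alpha L}\eta\Big)\frac{a^2}\alpha\fs .
\]
We choose $\eta=\max(1,2C_0/c_0)\,\varepsilon$, which is at most $1$ if $\varepsilon_0$ is small. The last bracket is then at least $c_0/2$. Since $a^2/\alpha=\alpha Z^2$, Theorem~\ref{th:coer} is proved, and Theorem~\ref{th:stab} with it.\qed

\section{Proof of Theorem \ref{th:cryst}}\label{sec:cryst}

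This section is independent of the previous two. We work under Assumption~\ref{ass}, and constants may now depend on $\alpha,\Lambda,Z,\ell$.

\subsection{Existence and properties of periodic minimizers}

Let $Q$ be admissible, so that $\|Q\|\le1$. The entries of $Q(x,y)$ and the kinetic part of $\kappa_Q(x)$ are sums of matrix elements of $Q$ between translates, by $x$ or $y$, of finitely many functions in the range of $\Pi$. Moreover $\int|Q(x,y)|^2dy\lesssim1$, so the region $|x-y|>R$ contributes $O(1/R)$ to $\kappa_Q(x)$. It follows that $\rho_Q(x)$ and $\kappa_Q(x)$ are uniformly bounded, and continuous in $Q$ for the weak operator topology. Also
\[
\Pi R_Q\Pi=\frac1{2\pi^2}\int_{|k|\le2\Lambda}\Pi e^{ik\cdot x}Qe^{-ik\cdot x}\Pi\,\frac{dk}{|k|^2}
\]
has norm $O(1)$.

The constraint set for $I_n$ is weakly compact and contains $Z\ell^{-3}\rho_{\max}^{-1}\Pi P^+$. So $I_n$ is attained. By convexity of this set, a minimizer $Q$ also minimizes the trace per cell of $H_QT$ over the competitors $T$. The bathtub principle in the Bloch fibers, which have bounded finite dimension, gives \eqref{eq:scf}.

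To see that $P=P^-+Q$ is a projector we follow Ghimenti and Lewin \cite{GL}. If it is not, there are $t>0$ and a set of quasi-momenta $\xi$ of positive measure on which $P_\xi$ has a measurable normalized eigenvector $f_\xi$ with eigenvalue in $[t,1-t]$. Choose two density points of this set, inside the Brillouin zone, which are Lebesgue points of $\xi\mapsto e^{-i\xi\cdot x}f_\xi$. Near them we find, for small $s$, subsets $\Omega_1,\Omega_2$ of measure $s$ and diameter $O(s^{1/3})$, on each of which these periodic functions have pairwise scalar products of modulus at least $1/2$. Let $T$ have the fibers $(\one_{\Omega_1}-\one_{\Omega_2})(\xi)|f_\xi\rangle\langle f_\xi|$.

Both $Q\pm tT$ are competitors, so the direct energy of $T$ is at least its exchange energy. The former is $O(s^2)$. The latter is a quadratic form in $\one_{\Omega_1}-\one_{\Omega_2}$, whose kernel is at least $c|\xi-\xi'|^{-2}$ on $\Omega_i\times\Omega_i$ and is bounded on $\Omega_1\times\Omega_2$. It is thus at least $cs^{4/3}-Cs^2$, a contradiction. This proves (i).

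\subsection{Comparison with a Yukawa interaction}

Let $\varrho$ be the convolution kernel of $\vartheta(p/2\Lambda)$, so that $\varrho*\rho_Q=\rho_Q$. Let $\nu_\infty=Z\sum_{j\in\ell\mathbb Z^3}\varrho(\cdot-j)$, and let $\nu_n$ be the same sum restricted to $j\in C_n$. The function $|x|^{-1}-\varrho*\varrho*|x|^{-1}$ decays rapidly, and its periodization is $G_\ell-\varrho*\varrho*G_\ell$. With $c_*=\frac\alpha2Z^2(M_\ell-\varrho*\varrho*G_\ell(0))$, we therefore have
\begin{align}
\cE(Q)&=\int\kappa_Q+\frac\alpha2D(\nu_n-\rho_Q)+c_*n^3+O(n^2),&&Q\in\cQ,\label{eq:fin}\\
\cE_n^{\rm per}(Q)&=\frac1{n^3}\int_{C_n}\kappa_Q+2\pi\alpha\ell^3\sum_{k\ne0}\frac{|f_k|^2}{|k|^2}+c_*,&&Q\in\cQ_n .\label{eq:per}
\end{align}
The remainder in \eqref{eq:fin} does not depend on $Q$. In \eqref{eq:per}, $\nu_\infty-\rho_Q=\sum_kf_ke^{ik\cdot x}$ is a trigonometric polynomial.

For $0<\mu\le1$, replace the sum in \eqref{eq:per} by $\sum_k|f_k|^2/(|k|^2+\mu^2)$, including $k=0$. Let $I_{n,\mu}$ be the minimum of the resulting functional over all of $\cQ_n$. The next lemma rests on a maximum principle of the kind used in Thomas--Fermi theory \cite{LiSi}.

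\begin{lemma}\label{lem:yuk}
We have $I_n\le I_{n,\mu}+C\mu^2$, with $C$ independent of $n$ and $\mu$.
\end{lemma}

\begin{proof}
Let $Q$ be a minimizer for $I_{n,\mu}$ and $\Phi=4\pi\alpha(\mu^2-\Delta)^{-1}(\nu_\infty-\rho_Q)$. As above, \eqref{eq:scf} holds with $\lambda=0$ and $H=\Pi(D^0-\Phi-\alpha R_Q)\Pi$. We claim that $M=\|\Phi\|_\infty$ is bounded independently of $n$ and $\mu$.

Since $\nu_\infty-\rho_Q$ is bounded, so are $\mu^2\Phi$ and $\Delta\Phi$. Hence $\|\nabla\Phi\|_\infty^2\lesssim\|\Phi\|_\infty\|\Delta\Phi\|_\infty\lesssim M$. Fix a real even Schwartz function $g$ with $\|g\|_2=1$ and $\widehat g$ supported in $B(0,\delta)$, where $\delta<\min(1,\pi/\ell)$. Then $\nu_\infty*g^2=Z/\ell^3$. With $(e_j)$ the standard basis of $\mathbb C^4$ and $g_{x,p,j}(y)=e^{ip\cdot y}g(y-x)e_j$, we have
\[
\rho_Q*g^2(x)=(2\pi)^{-3}\int\sum_{j=1}^4\langle g_{x,p,j},Qg_{x,p,j}\rangle\,dp .
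\]
Suppose that $M=\max\Phi$ is large, and let $x$ be a maximum point of $\Phi*g^2=\Phi+O(M^{1/2})$. Then $\Phi(x)\ge M/2$ and $(\mu^2-\Delta)(\Phi*g^2)(x)>0$. The latter means that $\rho_Q*g^2(x)<Z/\ell^3$.

On the other hand, for $|p|<\Lambda-\delta$ we have $\|(H+\Phi(x))g_{x,p,j}\|_2^2\le C_\delta M$, hence $\|\one_{[0,\infty)}(H)g_{x,p,j}\|_2^2\le C_\delta/M$. Since $\sum_j\langle g_{x,p,j},P^-g_{x,p,j}\rangle=2$, the integrand above is at least $2-C_\delta/M$ for such $p$. Thus
\[
\rho_Q*g^2(x)\ge\rho_{\max}-C\delta-C_\delta/M .
\]
For small $\delta$ and large $M$ this contradicts Assumption~\ref{ass}. If $M=-\min\Phi$, the same argument at a minimum point gives $Z/\ell^3<-\rho_{\max}+C\delta+C_\delta/M$, which is impossible too. The claim is proved.

The minimum $I_{n,\mu}$ is a locally Lipschitz function of $\mu^2$. Where its derivative exists, it equals $-(8\pi\alpha n^3)^{-1}\int_{C_n}\Phi^2\ge-C$. Finally, for fixed $n$ and $\mu\to0$, any weak limit of minimizers has $f_0=0$, so that $\lim_{\mu\to0}I_{n,\mu}\ge I_n$. Integrating in $\mu^2$ gives the lemma.
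\end{proof}

\subsection{The thermodynamic limit}

Let $\Theta=\Pi(\one_{C_n})^e\Pi$, a localization operator of the type used in \cite{HLS3}. It is trace class and commutes with $P^\pm$. It satisfies $0\le\Theta\le1$, and its translates by $n\ell\mathbb Z^3$ add up to $\Pi$. So, for admissible $Q$, we have $\Theta Q\Theta\in\cQ$, and the sum $Q^{\rm per}$ of the translates of $\Theta Q\Theta$ belongs to $\cQ_n$.

We say that a sequence of functions is a \emph{boundary term} if it is uniformly bounded, tends to zero uniformly as $\operatorname{dist}(x,\partial C_n)\to\infty$, and has $L^1$ norm $o(n^3)$. For $f$ in the range of $\Pi$, the function $x\mapsto\|(\Theta-\one_{C_n}(x))f(\cdot-x)\|_2^2$ is a boundary term. By the first paragraph of this section, so are
\begin{equation}\label{eq:bt}
\rho_{\Theta Q\Theta}-\one_{C_n}\rho_Q,\qquad\kappa_{\Theta Q\Theta}-\one_{C_n}\kappa_Q,\qquad\one_{C_n}(\rho_{Q^{\rm per}}-\rho_Q),\qquad\one_{C_n}(\kappa_{Q^{\rm per}}-\kappa_Q),
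\end{equation}
uniformly in $Q$. For the last two we also use that the other translates $\Theta'$ of $\Theta$ satisfy $\sum\|\Theta'f\|_2^2\le\|f\|_2^2-\|\Theta f\|_2^2$.

\begin{lemma}[Upper bound]\label{lem:up}
For every $m$, $\limsup_{n\to\infty}E_n^0/n^3\le I_m$.
\end{lemma}

\begin{proof}
Let $Q$ be a minimizer for $I_m$. The state $\Theta Q\Theta$ carries surface charges, which we have to screen. For $t\in(0,1)$ put
\[
f^t=\nu_\infty-(1-t)\rho_Q,\qquad f^{t,n}=\nu_n-(1-t)\rho_{\Theta Q\Theta}.
\]
The periodic function $f^t$ has mean $tZ/\ell^3$, and $f^{t,n}-\one_{C_n}f^t$ is a boundary term.

Let $\mathcal Y_\mu$ be the kernel of $\mu^2(\mu^2-\Delta)^{-1}$. It is a probability density with $\|\nabla\mathcal Y_\mu\|_1\lesssim\mu$, and it gives mass $O(\mu R)$ to any slab of width $R$. Hence $\|\mathcal Y_\mu*f^{t,n}\|_\infty\le tZ/\ell^3+o(1)$ as $\mu\to0$, uniformly in $n$. For small $\mu$, the function $s=(t\rho_{\max})^{-1}\mathcal Y_\mu*f^{t,n}$ thus satisfies $|s|\le1$. For fixed $t$ and $\mu$ it also satisfies $\|s\|_1\le\ell^3n^3+o(n^3)$.

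With $s_\pm$ the positive and negative parts of $s$, the operator $T=\Pi(P^+s_+P^+-P^-s_-P^-)\Pi$ is admissible and trace class. Its density is $\rho_{\max}\,\mathcal K*s$, where $\rho_{\max}\mathcal K(x-y)=|\Pi P^\pm(x,y)|^2$. This kernel is the same for both signs, because $\tr S(p)=0$. Convolution with $\mathcal K$ is a Fourier multiplier equal to $1+O(|k|)$. The trial state $\widetilde Q=(1-t)\Theta Q\Theta+tT\in\cQ$ satisfies
\[
\nu_n-\rho_{\widetilde Q}=f^{t,n}-\mathcal K*\mathcal Y_\mu*f^{t,n}.
\]
The integral of this function vanishes, so $N(\widetilde Q)=Zn^3$. Moreover
\[
D(\nu_n-\rho_{\widetilde Q})\le4\pi\int h_\mu\,|\widehat{f^{t,n}}|^2,\qquad h_\mu(k)=\frac{(|k|+C\mu^2)^2}{(|k|^2+\mu^2)^2}.
\]
As $h_\mu$ is bounded and continuous, the right side divided by $n^3$ tends to $4\pi\ell^3\sum_kh_\mu(k)|f^t_k|^2$. The term $k=0$ is $O(t^2)$, uniformly in $\mu$.

The kinetic energy is linear, $X^{1/2}$ is a norm, and $\Tr|T|\lesssim\|s\|_1$. So \eqref{eq:bt} gives $\int\kappa_{\widetilde Q}\le\int_{C_n}\kappa_Q+Ctn^3+o(n^3)$. We insert these bounds in \eqref{eq:fin} and let $n\to\infty$, then $\mu\to0$, then $t\to0$. By \eqref{eq:per} the limit is $I_m$.
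\end{proof}

\begin{lemma}[Lower bound]\label{lem:low}
We have $E_n/n^3\ge I_n-o(1)$ as $n\to\infty$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:up} we only need to consider states with $\cE(Q)\le Cn^3$. As $\alpha<4/\pi$, formulas \eqref{eq:pauli}, \eqref{eq:kato} and \eqref{eq:fin} give $\|Q\|_2^2\lesssim n^3$. Take a smooth function $0\le\chi\le1$ that equals $1$ outside $C_n$, vanishes in $C_n$ at distances larger than $\sqrt n$ from the boundary, and satisfies $|\nabla\chi|\lesssim n^{-1/2}$. Off the diagonal, the kernel of $E^{1/2}$ is $O(|x-y|^{-7/2}e^{-|x-y|/2})$. Hence $\|[E^{1/2},\chi]\|\lesssim n^{-1/2}$, and \eqref{eq:pauli} and \eqref{eq:kato} yield
\[
\int\chi^2\kappa_Q\ge\|\chi E^{1/2}Q\|_2^2-\frac\alpha2X(\chi Q)\ge-Cn^{5/2}.
\]
Since $\kappa_Q$ is bounded, $\int\kappa_Q\ge\int_{C_n}\kappa_Q-Cn^{5/2}$. Also, for fixed $\mu$,
\[
D(\nu_n-\rho_Q)\ge4\pi\int_{C_n}\big|(\mu^2-\Delta)^{-1/2}(\nu_n-\rho_Q)\big|^2 .
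\]
The operator $(\mu^2-\Delta)^{-1/2}$ has an integrable kernel. By \eqref{eq:bt}, we may therefore replace $Q$ by $Q^{\rm per}$ and $\nu_n$ by $\nu_\infty$ in the two integrals over $C_n$, at the cost of $o(n^3)$. With \eqref{eq:fin} and Lemma~\ref{lem:yuk} we obtain
\[
\cE(Q)/n^3\ge I_{n,\mu}-o(1)\ge I_n-C\mu^2-o(1).
\]
Since $\mu$ is arbitrary, the lemma follows.
\end{proof}

By \eqref{eq:per}, $I=\inf_mI_m$ is finite. The last two lemmas give
\[
I\le I_n\le E_n/n^3+o(1)\le E_n^0/n^3+o(1)\le I+o(1).
\]
This is (ii), and Theorem~\ref{th:cryst} is proved.\qed

\appendix

\section{Proof of Lemma \ref{lem:ker}}\label{app:A}

Write $E=E(p)$, $E'=E(p')$, $\lambda=\log E$, $\lambda'=\log E'$, $t=\lambda-\lambda'$ and $k=p-p'$. Then $\bE^2\approx EE'e^{|t|}$. We split integrals over the shells $\mathcal C_j=\{l:j\le\log E(l)<j+1\}$, $j\ge0$, on each of which the factors $g$ are constant up to a bounded ratio. We use three facts:
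\begin{gather}
\int_{\mathcal C_j}\frac{dl}{\sigma(p,l)^2E(l)^3}\lesssim1,\label{eq:A1}\\
\sigma(p,p')\lesssim\sigma(p,l)+\sigma(l,p'),\label{eq:A2}\\
\sum_je^{(j-\max(\lambda,\lambda'))_+}g(\lambda-j)g(j-\lambda')\lesssim g(t).\label{eq:A3}
\end{gather}
The first follows from $\sigma(p,l)^{-1}\le1+2E(l)/|p-l|$. The second is obvious if one term on the right exceeds $1/2$. Otherwise the three energies are comparable, and it is the triangle inequality. The third follows from $|\lambda-j|+|j-\lambda'|\ge|t|+(j-\max(\lambda,\lambda'))_+$ and from $\sum_j(1+|\lambda-j|)^{-2}(1+|j-\lambda'|)^{-2}\lesssim(1+|t|)^{-2}$.

\medskip\noindent\textbf{Estimate (ii).} We have $\bE\omega_2\approx e^{3|t|/2}g(t)|k|^{-2}\gtrsim|k|^{-2}$. Multiplying by $\sigma$ gives
\begin{equation}\label{eq:A4}
\bE\omega_1\gtrsim\sigma|k|^{-2}=(|k|\bE)^{-1}.
\end{equation}
Now use \eqref{eq:S}.

\medskip\noindent\textbf{Estimate (i).} The bound on $TT'$ follows from the Cauchy--Schwarz inequality on each shell, \eqref{eq:A1} and \eqref{eq:A3}. For $HT$ we use in addition that $\bE(p,l)\lesssim\bE(p,p')\,e^{(j-\max(\lambda,\lambda'))_+}$ on $\mathcal C_j$, and that, by \eqref{eq:A2},
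\[
\frac1{\sigma(p,l)^2\sigma(l,p')}\lesssim\frac1{\sigma(p,p')}\Big(\frac1{\sigma(p,l)^2}+\frac1{\sigma(l,p')^2}\Big).
\]
The bound on $TH$ follows by taking adjoints.

Next, $\widehat{R_T}(p,p')=(2\pi^2)^{-1}\int\widehat T(p+l,p'+l)|l|^{-2}dl$. Since $\bE\approx E(k)+|p|\approx E(k)+|p'|$,
\[
\omega_1\lesssim\frac1{|k|\bE\sqrt{EE'}}\lesssim\frac{h_k(p)+h_k(p')}{|k|},\qquad h_k(p)=|p|^{-1/2}(E(k)+|p|)^{-3/2}.
\]
The convolution $h_k*|\cdot|^{-2}$ is at most its value at the origin, which is $C/E(k)$. It is also at most $|\cdot|^{-2}*|\cdot|^{-2}=C/|p|$. Hence $R_T\prec(|k|\bE)^{-1}$, and \eqref{eq:A4} concludes.

\medskip\noindent\textbf{Estimates (iii) and (iv).} For $0\le s\le1$ we have $\bE\le2e^{|t|}E^sE'^{1-s}$. The function $e^{|t|}g(t)$ is summable over the shells, so \eqref{eq:A1} gives
\[
\int e^{|t|}\omega_2\,E'^{-3/2}\,dp'\lesssim E^{-3/2},\qquad\int e^{2|t|}\omega_1^2\,dp'\lesssim E^{-3}.
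\]
The first bound is the Schur test for (iii). The second gives (iv), by symmetry in $(p,p')$ and because $\int_{|p|\le2\Lambda}E^{-3}dp\lesssim L$.\qed

\section{Proof of Lemma \ref{lem:cut}}\label{app:B}

\noindent\textbf{Estimates (i) and (ii).} For the first bound in (i), use Kato's inequality on the frequencies $|p|\le1/r$, and $(r+|x|)^{-1}\le1/r$ on the others.

Recall that $\|E^{1/2}f\|_2^2\approx\|f\|_2^2+\iint|f(x)-f(y)|^2|x-y|^{-4}$. Let $B=\operatorname{supp}\chi$. When $\chi(x)\ge\chi(y)$, write
\[
\chi(x)f(x)-\chi(y)f(y)=\chi(y)(f(x)-f(y))+(\chi(x)-\chi(y))f(x).
\]
This shows that
\[
\|E^{1/2}\chi f\|_2^2\lesssim\iint_{B\times B}\frac{|f(x)-f(y)|^2}{|x-y|^4}+\Big(1+\frac1r\Big)\int_B|f|^2 .
\]
With Kato's inequality we get $\|\chi\|_{\rm reg}\lesssim1$, and summing over $k$ gives the first bound in (ii).

The operators $E^{1/2}T_k\chi_k$ are mutually orthogonal. For functions $f_k$ with disjoint supports, at most two of the differences $f_k(x)-f_k(y)$ are non-zero, so that $\|E^{1/2}\sum f_k\|_2^2\lesssim\sum\|E^{1/2}f_k\|_2^2$. These two remarks give the second bound. The third follows from
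\[
\Big\|E^{1/2}\sum_k\chi_kT\chi_k\Big\|_2^2\lesssim\sum_k\|E^{1/2}T\chi_k\|_2^2\le\|E^{1/2}T\|_2^2
\]
and the same estimate for $T^*$.

\medskip\noindent\textbf{Estimates (iii) and (iv).} Let $h(k)=(1+r|k|)^3|\widehat\chi(k)|$. Then $\|h\|_1\lesssim1$ and $\|h\|_2\lesssim r^{3/2}$. We claim that the kernel
\begin{equation}\label{eq:B1}
\big(1+(r|p|)^{-1/2}\big)\,h(p-p')
\end{equation}
defines an operator of norm $O(1)$. This follows from Young's inequality on $|p|>1/r$, and from $\|h*f\|_\infty\le\|h\|_2\|f\|_2$ on $|p|\le1/r$.

By \eqref{eq:S}, the kernels of $[E,\chi]$ and $[\tS,\chi]E$ are $O(h(p-p')/r)$. Since $\mu_r^{-1}\le r+|p|^{-1}$, the first bound in (iii) follows from \eqref{eq:B1}. It implies the second for $s=1$, because $\mu_r\le1/r$. We then interpolate with $s=0$.

If $\Pi(p)\ne\Pi(p')$, both $|p|$ and $|p'|$ are within $|k|=|p-p'|$ of $\Lambda$. In that case $(\varpi_r(p)\varpi_r(p'))^{-1/2}\le(1+r|k|)^2$. Moreover $E(p')/E(p)\le(1+r|k|)(1+(r|p|)^{-1})$. So the first operator in (iv) is dominated by \eqref{eq:B1}. The second bound in (iv) follows from Young's inequality and from $(E\varpi_r)(p)\lesssim(1+r|k|)^3\big((E\varpi_r)(p')+1/r\big)$.

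\medskip\noindent\textbf{Estimates (v) and (vi).} By \eqref{eq:S} and the support of $\tS$,
\begin{equation}\label{eq:B2}
\int\frac{|\tS(p)-\tS(p-k)|^2}{E(p)}\,dp\lesssim L|k|^2 .
\end{equation}
This gives (v). For (vi), split $f=f_1+f_2$ into the frequencies below and above $1/r$. Then $\|f_1\|_\infty\lesssim1/r$ and $\|f_2\|_2^2\lesssim r$, which proves the first bound. By (v), $\|E^{-1/2}[\tS,\chi]f_1\|_2^2\lesssim r^{-2}L\|\nabla\chi\|_2^2\lesssim L/r$. By \eqref{eq:B2} and Minkowski's inequality, the kernel $\mathcal T(x,y)$ of $E^{-1/2}[\tS,\chi]$ satisfies
\[
\|\mathcal T(\cdot,y)\|_2\lesssim L^{1/2}\int|k||\widehat\chi(k)|\,dk\lesssim L^{1/2}/r
\]
for every $y$. Hence $\|E^{-1/2}[\tS,\chi]f_2\|_2^2\lesssim L/r$.\qed

\renewcommand{\refname}{Bibliography}
\begin{thebibliography}{99}\small
\bibitem{ASS} J. Avron, R. Seiler, B. Simon. The index of a pair of projections. \emph{J. Funct. Anal.} 120 (1994), 220--237.
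\bibitem{BBHS} V. Bach, J.-M. Barbaroux, B. Helffer, H. Siedentop. On the stability of the relativistic electron-positron field. \emph{Comm. Math. Phys.} 201 (1999), 445--460.
\bibitem{Bax} J. R. Baxter. Inequalities for potentials of particle systems. \emph{Illinois J. Math.} 24 (1980), 645--652.
\bibitem{CDL} \'E. Canc\`es, A. Deleurence, M. Lewin. A new approach to the modeling of local defects in crystals: the reduced Hartree--Fock case. \emph{Comm. Math. Phys.} 281 (2008), 129--177.
\bibitem{CLL} I. Catto, C. Le Bris, P.-L. Lions. On the thermodynamic limit for Hartree--Fock type models. \emph{Ann. Inst. H. Poincar\'e C} 18 (2001), 687--760.
\bibitem{CMPS} I. Catto, L. Meng, \'E. Paturel, \'E. S\'er\'e. Existence of minimizers for the Dirac--Fock model of crystals. arXiv:2212.01142.
\bibitem{CI} P. Chaix, D. Iracane. From quantum electrodynamics to mean-field theory I. \emph{J. Phys. B} 22 (1989), 3791--3814.
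\bibitem{CIL} P. Chaix, D. Iracane, P.-L. Lions. From quantum electrodynamics to mean-field theory II. \emph{J. Phys. B} 22 (1989), 3815--3828.
\bibitem{Con} J. G. Conlon. The ground state energy of a classical gas. \emph{Comm. Math. Phys.} 94 (1984), 439--458.
\bibitem{Dau} I. Daubechies. An uncertainty principle for fermions with generalized kinetic energy. \emph{Comm. Math. Phys.} 90 (1983), 511--520.
\bibitem{Fef} C. Fefferman. The thermodynamic limit for a crystal. \emph{Comm. Math. Phys.} 98 (1985), 289--311.
\bibitem{FdL} C. Fefferman, R. de la Llave. Relativistic stability of matter I. \emph{Rev. Mat. Iberoamericana} 2 (1986), 119--213.
\bibitem{GL} M. Ghimenti, M. Lewin. Properties of periodic Hartree--Fock minimizers. \emph{Calc. Var. Partial Differential Equations} 35 (2009), 39--56.
\bibitem{HLS1} C. Hainzl, M. Lewin, \'E. S\'er\'e. Existence of a stable polarized vacuum in the Bogoliubov--Dirac--Fock approximation. \emph{Comm. Math. Phys.} 257 (2005), 515--562.
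\bibitem{HLS2} C. Hainzl, M. Lewin, \'E. S\'er\'e. Self-consistent solution for the polarized vacuum in a no-photon QED model. \emph{J. Phys. A} 38 (2005), 4483--4499.
\bibitem{HLS3} C. Hainzl, M. Lewin, \'E. S\'er\'e. Existence of atoms and molecules in the mean-field approximation of no-photon quantum electrodynamics. \emph{Arch. Ration. Mech. Anal.} 192 (2009), 453--499.
\bibitem{HLSo} C. Hainzl, M. Lewin, J. P. Solovej. The mean-field approximation in quantum electrodynamics: the no-photon case. \emph{Comm. Pure Appl. Math.} 60 (2007), 546--596.
\bibitem{HLSo2} C. Hainzl, M. Lewin, J. P. Solovej. The thermodynamic limit of quantum Coulomb systems I, II. \emph{Adv. Math.} 221 (2009), 454--546.
\bibitem{LL} E. H. Lieb, M. Loss. Stability of a model of relativistic quantum electrodynamics. \emph{Comm. Math. Phys.} 228 (2002), 561--588.
\bibitem{LS} E. H. Lieb, R. Seiringer. \emph{The Stability of Matter in Quantum Mechanics}. Cambridge University Press, 2010.
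\bibitem{LSS} E. H. Lieb, H. Siedentop, J. P. Solovej. Stability and instability of relativistic electrons in classical electromagnetic fields. \emph{J. Stat. Phys.} 89 (1997), 37--59.
\bibitem{LiSi} E. H. Lieb, B. Simon. The Thomas--Fermi theory of atoms, molecules and solids. \emph{Adv. Math.} 23 (1977), 22--116.
\bibitem{LY} E. H. Lieb, H.-T. Yau. The stability and instability of relativistic matter. \emph{Comm. Math. Phys.} 118 (1988), 177--213.
\bibitem{Sok} J. Sok. Absence of binding in a mean-field approximation of quantum electrodynamics. arXiv:1407.1600.
\end{thebibliography}

\end{document}
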